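\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{constructionlemma}[theorem]{Construction Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\NN}{\mathbf N}
\newcommand{\FF}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Acrys}{A_{\mathrm{crys}}}
\newcommand{\Bcrys}{B_{\mathrm{crys}}}
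\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\Xtilde}{\widetilde X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title[Negative $K$-Theory and Gersten Injectivity]{Negative $K$-Theory and the Failure of Gersten Injectivity for Formal Power Series and Witt Vector Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fontaine's ring $\Ainf=W(\OO_F)$ is often compared with a two-dimensional
regular local ring. We prove that algebraic $K$-theory distinguishes the two for
every perfectoid field $F$ of characteristic $p$: both $K_{-2}(\Ainf)$ and the kernel of
$K_3(\Ainf)\to K_3(\Frac\Ainf)$ have rank at least $2^{\aleph_0}$. The
statement about $K_{-2}$ also holds for the Witt vectors of every perfect ring
of positive dimension, for power series over every nondiscrete valuation ring of rank
one, and for $\Bcrys$. Together with Wang's coherence theorem, this gives
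commutative regular coherent local domains that have nonzero negative $K$-theory
and violate Gersten injectivity. In particular, Schlichting's vanishing
conjecture fails for the finitely presented modules over a commutative ring. The
classes are pulled back from a cusp singularity by lacunary series, and are
detected by a path of valuations that winds infinitely often around the cusp.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}

Let $F$ be a perfect field of characteristic $p$, complete for a nontrivial
valuation of rank one. The ring $\Ainf=W(\OO_F)$ is used in $p$-adic Hodge theory
much as one would use a regular local ring of dimension two, and one would like
to know how far this can be justified. Kedlaya proved that vector bundles on its
punctured spectrum are trivial, but that $\Ainf$ is not coherent unless the value
group is $\RR$ \cite{Kedlaya}. Its Krull dimension is infinite \cite{LangLudwig},
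as is that of $V[[T]]$ for a nondiscrete valuation ring $V$ of rank one
\cite{Arnold}.

Wang recently found the case in which the comparison is closest. If the value
group is $\RR$, then $\Ainf$ is coherent exactly when $F$ is spherically
complete, and the same holds for $\OO_F[[T]]$ in any characteristic
\cite[Theorem~1.1]{Wang}. Aouichaoui, Jones and Wang then determined all
valuation rings $V$ for which $V[[T]]$ is coherent, and showed that in rank one
these are the rings for which $V[[T]]$ has the expected weak dimension \cite{AJW}.
Call a ring \emph{regular coherent} if every finitely presented module has a finite
resolution by finitely generated projective modules. Wang's rings are
regular coherent, with resolutions of length at most two.

Regularity has two basic consequences in algebraic $K$-theory. The negative
$K$-groups of a regular Noetherian ring vanish \cite{Bass}. For a regular local
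ring $A$ containing a field, the maps $K_n(A)\to K_n(\Frac A)$ are injective, as
Gersten conjectured \cite{Quillen,Panin}. Both facts have non-Noetherian
counterparts: vanishing holds for all valuation rings, and injectivity holds for
those of characteristic $p$ \cite{KellyMorrow}.

For a regular coherent ring, $K_{-1}$ is always zero. The lower groups are
known to vanish when all polynomial rings over it are coherent as well
\cite{AGH}; this extra hypothesis goes back to Gersten \cite{Gersten}.
Schlichting conjectured that the negative $K$-groups of every small abelian category
vanish \cite{Schlichting}, which would make the hypothesis unnecessary.
Antieau, Gepner and Heller extended the conjecture to stable $\infty$-categories with a bounded
$t$-structure \cite{AGH}. Neeman disproved both conjectures, using acyclic
complexes of vector bundles on a singular projective curve \cite{Neeman}. His
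example does not decide the question for commutative rings, and we know of no earlier
commutative regular coherent ring with a nonzero negative $K$-group.

\subsection{Main result}

We show that both consequences of regularity fail for $\Ainf$, whatever the field
$F$. The rank of an abelian group $G$ means $\dim_\QQ(G\otimes\QQ)$.

\begin{theorem}\label{thm:main}
Let $A$ be either $W(R)$, where $R$ is a perfect $\FF_p$-algebra of positive
Krull dimension, or $V[[T]]$, where $V$ is a nondiscrete valuation ring of rank one.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=2pt,topsep=3pt]
\item The group $K_{-2}(A)$ has rank at least $2^{\aleph_0}$.
\item Assume that $R$ is a domain, respectively that $\QQ\subseteq V$. Then the
kernel of
\[
K_n(A)\longrightarrow K_n(\Frac A)
\]
has rank at least $2^{\aleph_0}$ for every positive $n\equiv3\pmod4$. If $A$ contains a
root of unity of order at least $3$, this holds for every odd $n\geq3$.
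\end{enumerate}
\end{theorem}

In particular, both parts apply to the usual ring $\Ainf=W(\OO_{\CC_p^\flat})$,
and part~(ii) does so in all odd degrees $n\geq3$. Wang's theorem turns
Theorem~\ref{thm:main} into a statement about regular coherent rings.

\begin{corollary}\label{cor:coherent}
Let $F$ be spherically complete with value group $\RR$. Let $A=\OO_F[[T]]$, or let
$A=W(\OO_F)$ with $F$ perfect of characteristic $p$. Then $A$ is a coherent local
domain over which every finitely presented module has a finite free resolution
of length at most two. Nevertheless:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=2pt,topsep=3pt]
\item the abelian category of finitely presented $A$-modules has $K_{-2}\neq0$;
\item some finitely generated projective $A[t_1^{\pm1},t_2^{\pm1}]$-module is not
stably free;
\item in the Witt vector case, and in the power series case when
$\QQ\subseteq\OO_F$, the map $K_3(A)\to K_3(\Frac A)$ is not injective, even
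after tensoring with $\QQ$.
\end{enumerate}
\end{corollary}

\begin{remark}
The conjectures of Schlichting and of Antieau--Gepner--Heller therefore fail for
coherent sheaves and perfect complexes on an affine scheme. Neither the degree
nor the length of the resolutions in Corollary~\ref{cor:coherent}(i) can be
improved. The group $K_{-1}$ of an abelian category is zero \cite{Schlichting},
and a local domain with such resolutions of length one is a valuation ring.
Part~(iii) applies to $\OO_F[[T]]$ for the Hahn field $F=\CC((t^\RR))$. So the
theorem of Quillen and Panin does not extend to regular coherent local
$\CC$-algebras.
\end{remark}

The classes also survive in the crystalline period rings.

\begin{theorem}\label{thm:periods}
For Fontaine's rings attached to $\CC_p$, the image of
$K_{-2}(\Ainf)\to K_{-2}(\Bcrys)$ has rank at least $2^{\aleph_0}$. In particular,
$K_{-2}$ is nonzero for each of $\Ainf[1/p]$, $\Acrys$, $\Bcrys^+$ and $\Bcrys$.
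\end{theorem}

\subsection{Strategy and organization}

Weibel showed that $K_{-2}$ of a normal surface counts the loops in the
exceptional curve of a resolution \cite{Weibel}. Section~\ref{sec:cusps} writes
down a universal singularity with such a loop, together with a class $\kappa$ in its $K_{-2}$.
Section~\ref{sec:winding} shows that a pullback of $\kappa$ is nonzero if some path
of valuations winds around the loop an unbounded number of times. The mechanism
is the one behind Dowker's observation that the Stone--\v Cech compactification
of the line has nonzero $H^1$ \cite{Dowker}. Section~\ref{sec:regulators}
multiplies $\kappa$ by a Borel class and detects the product in Deligne
cohomology. Section~\ref{sec:series} constructs the maps to the singularity and
the path of valuations. The series used there imitate the Fourier expansions at
a Hilbert modular cusp \cite{Hirzebruch}; rapidly varying Newton polygons also
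underlie \cite{Arnold,LangLudwig}. Section~\ref{sec:applications} treats
coherent rings and period rings.

\section{Cusps and their \texorpdfstring{$K$}{K}-theory classes}\label{sec:cusps}

In this section we attach a class in $K_{-2}$ to four elements satisfying two
equations, and describe its image in any cohomology theory with cdh descent.

Rings are commutative, $\NN$ contains $0$, and $K$ denotes nonconnective
$K$-theory. We regard complexes as spectra, so that $\pi_{-i}=H^i$. For a presheaf
of spectra $\cF$ and a closed subscheme $Z\subseteq X$, we write $\cF(X,Z)$ for the
fiber of $\cF(X)\to\cF(Z)$. An \emph{abstract blow-up square} consists of a closed
subscheme $Z\subseteq X$, a proper map $\Xtilde\to X$ that is an isomorphism over
$X\setminus Z$, and the preimage $E$ of $Z$. If $\cF$ is a cdh sheaf, then
$\cF(X,Z)\to\cF(\Xtilde,E)$ is an equivalence. We use three published results.
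\begin{enumerate}[label=\textup{(K\arabic*)},leftmargin=3em,itemsep=2pt,topsep=3pt]
\item $K$-theory satisfies Zariski descent and commutes with filtered colimits of
rings \cite{TT}.
\item For an abstract blow-up square of Noetherian schemes, let $Z_m$ and $E_m$ be
the infinitesimal thickenings of $Z=Z_1$ and $E=E_1$. Then
$\{K_i(X,Z_m)\}_m\to\{K_i(\Xtilde,E_m)\}_m$ is an isomorphism of pro-groups for
every $i$ \cite[Theorem~A]{KST}.
\item On Noetherian schemes of finite dimension, homotopy $K$-theory $KH$ is a cdh
sheaf \cite{Cisinski}. Its cdh homotopy sheaves vanish in negative degrees and
equal $\ZZ$ in degree zero \cite[\S6]{KST}. Truncation thus gives a rank map
$KH\to R\Gamma_{\cdh}(-,\ZZ)$, which sends $1$ to $1$.
\end{enumerate}

A \emph{cusp} in a ring $S$ is a family $f=(f_c)_{c\in\ZZ/4}$ of elements of $S$,
together with a choice of elements $y_c,z_c\in S$ such that
\begin{equation}\label{eq:cusp}
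f_0f_2=\sum_{c}y_cf_c^3,\qquad f_1f_3=\sum_c z_cf_c^3.
\end{equation}
Equivalently, it is a homomorphism $C\to S$, where $C$ is the ring with twelve
generators $f_c,y_c,z_c$ and the two relations \eqref{eq:cusp}.

Blow up $\Spec C$ along $(f_0,f_1,f_2,f_3)$, and view the result inside
$\PP^3_C$ with coordinates $X_c$. On the blow-up we have
$X_0X_2=\sum y_cf_cX_c^2$ and $X_1X_3=\sum z_cf_cX_c^2$. The exceptional divisor therefore
lies in the quadrilateral $X_0X_2=X_1X_3=0$.

Now let $f$ be a cusp in a Noetherian ring $B$ of finite dimension, and put
$X=\Spec B$. Base change along $C\to B$ gives an abstract blow-up square
$(X,Z_f,\Xtilde_f,E_f)$. The open sets $U_c=\{X_c\neq0\}$ cover $E_f$, and
$U_0\cap U_2=U_1\cap U_3=\varnothing$. Hence $E_f$ is the union of the two open sets
$U_0\sqcup U_2$ and $U_1\sqcup U_3$, whose intersection is
$\bigsqcup_c(U_c\cap U_{c+1})$.

Let $\cF$ be a cdh sheaf of spectra and let $e\in\pi_i\cF(X)$. Consider the
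element over this intersection that equals $e$ on $U_3\cap U_0$ and zero on the other
three pieces. Denote its Mayer--Vietoris boundary by
$\theta_f(e)\in\pi_{i-1}\cF(E_f)$, and let $\xi_f(e)$ be the image of $\theta_f(e)$
under
\begin{equation}\label{eq:xi}
\pi_{i-1}\cF(E_f)\xrightarrow{\ \delta\ }\pi_{i-2}\cF(\Xtilde_f,E_f)
\cong\pi_{i-2}\cF(X,Z_f)\longrightarrow\pi_{i-2}\cF(X).
\end{equation}
The operator $\xi_f$ is additive, and it is natural in both $B$ and $\cF$.

For $\cF=R\Gamma_{\cdh}(-,\ZZ)$ we will need an explicit cocycle. Define
$\epsilon(a)\in\{-1,0,1\}$ by $\epsilon(a)\equiv a\pmod4$, for $a\not\equiv2\pmod 4$.
Up to a universal sign,
\begin{equation}\label{eq:cocycle}
4\theta_f(1)\in H^1_{\cdh}(E_f,\ZZ)\text{ is the class of the \v Cech cocycle }
\epsilon(c'-c)\text{ on }U_c\cap U_{c'}.
\end{equation}
Indeed, $\theta_f(1)$ is represented up to sign by the alternating cocycle $\vartheta$ with
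$\vartheta_{30}=1$ and $\vartheta_{01}=\vartheta_{12}=\vartheta_{23}=0$. For
representatives $c,c'\in\{0,1,2,3\}$ one has
$\epsilon(c'-c)=c'-c+4\vartheta_{cc'}$.

\begin{proposition}\label{prop:kappa}
There is a class $\kappa\in K_{-2}(C)$ with the following property. For a cusp $f$
in a ring $S$, write $\kappa(f)\in K_{-2}(S)$ for its pullback. If $S$ is
Noetherian of finite dimension and $\beta\in K_i(S)$, then the image of
$\beta\cdot\kappa(f)$ in $KH_{i-2}(S)$ is $\pm\xi_f(\beta)$, with a sign depending only
on $i$.
\end{proposition}

\begin{proof}
Consider the square over $X=\Spec C$. All the thickenings $E_m$ have the same
underlying space, and so carry the same open cover. By (K1), the Mayer--Vietoris
construction applied to $1$ gives a compatible system of classes in $K_{-1}(E_m)$.
Their boundaries form an element of $\varprojlim_mK_{-2}(\Xtilde,E_m)$, and by (K2) this group
equals $\varprojlim_mK_{-2}(X,Z_m)$. Take the component with $m=1$, and let $\kappa$ be
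its image in $K_{-2}(C)$.

By construction $\kappa$ maps to $\xi(1)$ in $KH_{-2}(C)$, so $\kappa(f)$ maps to
$\xi_f(1)$. Multiplication by $\beta$ is a morphism $\Sigma^iKH\to KH$ of sheaves
on $S$-schemes. The assertion follows from the naturality of $\xi_f$.
\end{proof}

\section{Paths of valuations and winding}\label{sec:winding}

We now give a criterion for the classes $\kappa(f)$, and for their products with
Borel classes, to be nonzero.

A valuation on a ring $S$ will mean a map $w\colon S\to[0,\infty]$ with $w(0)=\infty$,
$w(1)=0$, $w(xy)=w(x)+w(y)$ and $w(x+y)\geq\min\{w(x),w(y)\}$. A \emph{path} on
$S$ is a family $(w_s)_{s>0}$ of valuations such that $w_s(\ZZ)\subseteq\{0,\infty\}$
and
\begin{equation}\label{eq:path}
w_s\leq w_{s'}\leq\frac{s'}{s}\,w_s\qquad(0<s\leq s').
\end{equation}
By \eqref{eq:path}, the \emph{support} $\mathfrak p=\{w_s=\infty\}$ and the
\emph{center} $\mathfrak q=\{w_s>0\}$ are prime ideals that do not depend on $s$. For
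$x\notin\mathfrak p$, the function $s\mapsto w_s(x)$ is continuous. The path
extends to the local domain $\overline S=(S/\mathfrak p)_{\mathfrak q}$. This ring
contains a field, since an integer lying in $\mathfrak q$ lies in $\mathfrak p$.

Fix an integer $N\geq8$, and put
\[
\ell_n(s)=N^{-n}+sN^n\qquad(n\in\ZZ,\ s>0).
\]
A \emph{walk} is a function $g\colon\NN\to\ZZ$ with $|g(n+1)-g(n)|=1$ for all $n$.
Given a path, we say that a cusp $f$ \emph{follows} $g$ if
\begin{equation}\label{eq:follows}
w_s(f_c)=\inf\{\ell_n(s)\mid n\in\ZZ,\ g(|n|)\equiv c\pmod4\}
\qquad(s>0,\ c\in\ZZ/4),
\end{equation}
where $\inf\varnothing=\infty$.

\begin{theorem}\label{thm:criterion}
Let $S$ be a ring with a path, and let $f^{(1)},\dots,f^{(k)}$ be cusps in $S$ that
follow walks $g_1,\dots,g_k$. Let $e_1,\dots,e_k$ be integers such that
$\sum e_ig_i$ is unbounded, and put $\gamma=\sum e_i\kappa(f^{(i)})\in K_{-2}(S)$.
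\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em,itemsep=2pt,topsep=3pt]
\item One has $\gamma\neq0$.
\item Suppose that $w_s$ vanishes on the nonzero integers. Let $L$ be a number
field, let $\OO_L\to S$ be a homomorphism, and let $\beta\in K_{2j-1}(\OO_L)$ have
infinite order, where $j\geq3$. Then $\beta\cdot\gamma\neq0$ in $K_{2j-3}(S)$.
\end{enumerate}
\end{theorem}

Both parts will be reduced to the following statement about varieties.

\begin{proposition}\label{prop:winding}
Let $B$ be a finitely generated domain over a field $k_0$, equipped with a path whose
support is zero. Let $f^{(1)},\dots,f^{(k)}$ be cusps in $B$ that follow walks
$g_1,\dots,g_k$. If
\[
\sum_ie_i\,\xi_{f^{(i)}}(1)=0\quad\text{in }H^2_{\cdh}(\Spec B,\ZZ),
\]
then $\sum e_ig_i$ is bounded.
\end{proposition}

\begin{proof}
Let $z\in X=\Spec B$ be the center. Lift a transcendence basis of its residue
field over $k_0$ to $B$, and invert the nonzero polynomials in these lifts. After
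enlarging $k_0$ accordingly, we may assume that $z$ is a closed point. All
cohomology below is cdh cohomology with coefficients in $\ZZ$. Write
$(X,Z_i,\Xtilde_i,E_i)$ for the square attached to $f^{(i)}$, and put
$\theta_i=\theta_{f^{(i)}}(1)\in H^1(E_i)$.

By \eqref{eq:follows}, the ideal $I_i$ generated by the four elements $f^{(i)}_c$ is nonzero,
and $z\in Z_i$. Let $Y\to X$ be a projective birational morphism, with $Y$
integral, such that every $I_i\OO_Y$ is invertible. Let $Y_z$ be its fiber
over $z$. For each $i$, the universal property of the blow-up gives a map of pairs
$(Y,Y_z)\to(\Xtilde_i,E_i)$ lying over $(X,z)\to(X,Z_i)$.

We first show that, for a suitable $Y$,
\begin{equation}\label{eq:fiber-trivial}
\sum_ie_i\,\theta_i|_{Y_z}=0\quad\text{in }H^1(Y_z).
\end{equation}
Definition \eqref{eq:xi} provides a lift of $\xi_{f^{(i)}}(1)$ to $H^2(X,Z_i)$. Let
$\xi_i'\in H^2(X,z)$ be its restriction. The pullback of $\xi'_i$ to $H^2(Y,Y_z)$
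is $\delta(\theta_i|_{Y_z})$. Every cdh cover of a field splits, so $H^1(z)=0$ and
$H^2(X,z)\to H^2(X)$ is injective. Our hypothesis therefore gives
$\sum e_i\xi_i'=0$. Consequently the left side of \eqref{eq:fiber-trivial} is
killed by $\delta$, and is the restriction of a class $\alpha\in H^1(Y)$.

The $\ZZ$-torsor $\alpha$ is trivial on some cdh cover of $Y$. Every cdh cover is
refined by a Nisnevich cover of a proper cdh cover \cite[Proposition~5.9]{SV}, and a
proper cdh cover of $Y$ contains a closed subvariety birational to $Y$. By Chow's
lemma and normalization, there is thus a projective birational map $Y'\to Y$, with
$Y'$ normal, over which $\alpha$ is trivial locally for the Nisnevich topology. An
\'etale $\ZZ$-torsor on a normal variety is trivial. Replacing $Y$ by $Y'$ gives
\eqref{eq:fiber-trivial}.

For $\mathbf c=(c_1,\dots,c_k)\in(\ZZ/4)^k$, let $U_{\mathbf c}\subseteq Y_z$ be
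the open set of points at which $f^{(i)}_{c_i}$ generates $I_i\OO_Y$ for every $i$.
These sets cover $Y_z$. The first \v Cech cohomology group of a cover injects into $H^1$.
Hence \eqref{eq:cocycle} and \eqref{eq:fiber-trivial} give locally
constant functions $u_{\mathbf c}\colon U_{\mathbf c}\to\ZZ$ such that
\begin{equation}\label{eq:coboundary}
u_{\mathbf c'}-u_{\mathbf c}=\sum_ie_i\,\epsilon(c_i'-c_i)
\quad\text{on }U_{\mathbf c}\cap U_{\mathbf c'}.
\end{equation}
Since $Y_z$ is Noetherian, these functions take only finitely many values.

We now follow the path on $Y_z$. Each $w_s$ extends to $\Frac B$, and by properness it has a
center $y_s\in Y_z$. We claim that $y_{s'}$ lies in the closure of
$y_s$ for all $s'$ near $s$. Embed $Y$ in $\PP^m_B$, and let $(b_0:\dots:b_m)$,
with $b_l\in B$, be its generic point. A homogeneous polynomial $G$ over $B$
vanishes at $y_s$ if and only if
\[
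w_s\bigl(G(b_0,\dots,b_m)\bigr)>\deg(G)\cdot\min_lw_s(b_l).
\]
This is an open condition on $s$. The closure of $y_s$ is cut out by finitely many
such polynomials, which proves the claim.

Let $D(s)$ be the set of $n\in\ZZ$ at which $\ell_n(s)$ is smallest. By strict
convexity in $n$, it consists of one integer or of two consecutive integers. We
have $D(s')\subseteq D(s)$ for $s'$ near $s$, and $D(N^{-2n})=\{n\}$. Put
$\mathbf c(n)=(g_i(|n|)\bmod4)_i$. If $n\in D(s)$, then \eqref{eq:follows} shows
that $f^{(i)}_{c_i(n)}$ has the least valuation among the four generators of $I_i$.
Thus $y_s\in U_{\mathbf c(n)}$, and we may define
\[
\Phi(s)=\sum_ie_i\,g_i(|n|)-u_{\mathbf c(n)}(y_s)\qquad(n\in D(s)).
\]
Since walks have steps $\pm1$, equation \eqref{eq:coboundary} shows that this does not depend
on the choice of $n\in D(s)$.

For $s'$ near $s$, choose $n\in D(s')\subseteq D(s)$. Then $y_s$ and its
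specialization $y_{s'}$ both lie in $U_{\mathbf c(n)}$, so $u_{\mathbf c(n)}$
takes the same value at them. Hence $\Phi$ is locally constant on $(0,\infty)$, and
therefore constant. Taking $s=N^{-2n}$ for $n\in\NN$, and using the boundedness of the
$u_{\mathbf c}$, we conclude that $\sum e_ig_i$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}\textup{(i)}]
Suppose that $\gamma=0$. Then $\gamma$ vanishes over $\overline S$. By (K1), it
already vanishes over some subalgebra $B\subseteq\overline S$ that is finitely generated over
the prime field and contains the elements defining the cusps. The path restricts to a
path on $B$ with zero support. Proposition~\ref{prop:kappa} and the rank map (K3)
give $\sum e_i\xi_{f^{(i)}}(1)=0$ in $H^2_{\cdh}(\Spec B,\ZZ)$. This contradicts
Proposition~\ref{prop:winding}.
\end{proof}

\section{Regulators and positive degrees}\label{sec:regulators}

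Part (ii) of Theorem~\ref{thm:criterion} rests on two facts. The classes
$\xi_f(1)$ remain visible in singular cohomology, and the Hodge filtration on $H^2$
stops at $F^2$. The first fact is a standard consequence of the theory of weights.

\begin{lemma}\label{lem:betti}
Let $L\subseteq\CC$ be a number field and let $X$ be a variety over $L$. The natural
map $H^2_{\cdh}(X,\ZZ)\otimes\QQ\to H^2(X(\CC),\QQ)$ is injective.
\end{lemma}

\begin{proof}
By resolution of singularities, $X$ has a proper cdh hypercover $X_\bullet\to X$ by smooth
$L$-schemes. A constant sheaf has no higher cdh cohomology on a smooth scheme in
characteristic zero \cite[\S5]{SV}. The source of the map is therefore the second
cohomology of the complex $H^0(X_\bullet,\QQ)$. This complex consists of the Galois
invariants in $H^0(X_{\bullet,\overline L},\QQ)=H^0(X_\bullet(\CC),\QQ)$, and taking
invariants is exact on discrete $\QQ$-representations. So the source injects into the
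term $E_2^{2,0}$ of the spectral sequence
\[
E_1^{a,b}=H^b(X_a(\CC),\QQ)\Longrightarrow H^{a+b}(X(\CC),\QQ).
\]
This is a spectral sequence of mixed Hodge structures \cite[\S8.3]{Deligne}. The
term $E_2^{0,1}$ has weights at least $1$, while $E_2^{2,0}$ has weight $0$. The
differential between them vanishes, so $E_2^{2,0}$ injects into
$H^2(X(\CC),\QQ)$.
\end{proof}

We recall what is needed about regulators. Put $\RR(j)=(2\pi\sqrt{-1})^j\RR$. For a smooth
complex variety $Y$, the Deligne--Beilinson complex $\mathcal D_j(Y)$ is the fiber of
\[
R\Gamma(Y(\CC),\RR(j))\oplus F^jR\Gamma(Y(\CC),\CC)\longrightarrow R\Gamma(Y(\CC),\CC).
\]
By descent from smooth hypercovers, it extends to a cdh sheaf on all complex
schemes of finite type \cite{Beilinson}. It comes with a morphism of sheaves
$\iota\colon R\Gamma(-(\CC),\CC)[-1]\to\mathcal D_j$. The term $F^j$ is computed
by logarithmic forms of degree at least $j$, so it has no cohomology in degrees
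below $j$. For $j\geq3$ and any $Y$, singular or not, we thus have an exact sequence
\begin{equation}\label{eq:deligne}
H^2(Y(\CC),\RR(j))\longrightarrow H^2(Y(\CC),\CC)\xrightarrow{\ \iota\ }H^3(\mathcal D_j(Y)).
\end{equation}
Similarly, $\iota$ identifies $H^1(\mathcal D_j(\Spec\CC))$ with $\CC/\RR(j)$.

Beilinson's regulator is induced by a morphism $K\to\mathcal D_j[2j]$ of presheaves of
spectra on smooth complex varieties \cite{Beilinson,BNT}. There $K$ agrees with $KH$, so
by cdh descent the regulator extends to a morphism of sheaves
\[
r\colon KH\longrightarrow\mathcal D_j[2j]
\]
on all complex schemes of finite type. Finally, let $\beta\in K_{2j-1}(\OO_L)$ have
infinite order, with $j\geq2$. By Borel's theorem \cite{Borel} and the comparison of
the two regulators \cite{Burgos}, there is an embedding $L\subseteq\CC$ for which
$r(\beta)\in\CC/\RR(j)$ is nonzero.

\begin{proof}[Proof of Theorem~\ref{thm:criterion}\textup{(ii)}]
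The nonzero integers are units in $\overline S$, so $\overline S$ is an
$L$-algebra. Suppose that $\beta\cdot\gamma=0$. By (K1), this relation holds over a
finitely generated $L$-subalgebra $B\subseteq\overline S$ containing the elements
that define the cusps. Put $X=\Spec B$ and $\Xi=\sum e_i\xi_{f^{(i)}}$. Choose
$L\subseteq\CC$ as above, and write $r(\beta)=\iota(b)$ with
$b\in\CC\setminus\RR(j)$.

By Proposition~\ref{prop:kappa}, $\Xi(\beta)=0$ in $KH_{2j-3}(X_\CC)$. Let
$\eta\in H^2(X(\CC),\QQ)$ be the image of $\Xi(1)\in H^2_{\cdh}(X,\ZZ)$. Apply the
naturality of $\Xi$ to $r$, to $\iota$, and to multiplication by $b$. Up to sign, it gives
\[
\iota(b\eta)=\Xi(\iota(b))=\Xi(r(\beta))=r(\Xi(\beta))=0.
\]
By \eqref{eq:deligne}, $b\eta$ lies in $H^2(X(\CC),\RR(j))$. Since $\eta$ is
rational and $b\notin\RR(j)$, this forces $\eta=0$. By Lemma~\ref{lem:betti}, there is an integer
$m\neq0$ with $m\,\Xi(1)=0$ in $H^2_{\cdh}(X,\ZZ)$. Now
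Proposition~\ref{prop:winding} shows that $m\sum e_ig_i$ is bounded, a contradiction.
\end{proof}

\section{Formal power series and Witt vectors}\label{sec:series}

It remains to supply the data required by Theorem~\ref{thm:criterion}. We first produce a
cusp from every walk, and then a single path along which all these cusps can be
followed.

\begin{constructionlemma}[Lacunary cusps]\label{constr:cusp}
Let $A$ be a ring that is complete and separated for the $\pi$-adic topology, where
$\pi\in A$. Let $b_n\in A$, for $n\in\NN$, satisfy $b_{n+1}^4\mid b_n$. For a walk $h$, put
\[
m_n=b_n\pi^{N^n},\qquad f_c=\sum_{h(n)\equiv c\ (\mathrm{mod}\ 4)}m_n
\qquad(c\in\ZZ/4).
\]
Then $f_0f_2$ and $f_1f_3$ belong to $(f_0^3,f_1^3,f_2^3,f_3^3)$. Thus the $f_c$
form a cusp.
\end{constructionlemma}

\begin{proof}
Since $m_n\to0$, the following sets are well defined, and they are ideals of $A$:
\[
J=\Bigl\{\sum_nx_nm_n^4\Bigm|x_n\in A\Bigr\},\qquad
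Q=\Bigl\{\sum_{n'\geq n+2}x_{n,n'}m_nm_{n'}\Bigm|x_{n,n'}\in A\Bigr\}.
\]
Let $n'\geq n+2$. We have $b_{n+1}^4\mid b_n$ and
$N^{n'}-4N^{n+1}\geq N^{n'-1}\geq n'$, so
\[
m_nm_{n'}\in\pi^{n'}m_{n+1}^4A.
\]
Summing first over $n'$ and then over $n$ gives $Q\subseteq\pi J$.

If $h(n)\equiv h(n')\pmod2$, then $n\equiv n'\pmod 2$. If moreover $n\neq n'$, then
$|n-n'|\geq2$. In particular $f_0f_2$ and $f_1f_3$ belong to $Q$. It therefore suffices to
prove that $J$ is contained in $I=(f_0^3,f_1^3,f_2^3,f_3^3)$.

If $h(n)\equiv c\pmod4$, write $f_c=m_n+u_n$. The sum $u_n$ involves only terms $m_{n'}$
with $|n-n'|\geq2$, and
\[
m_n^4=m_nf_c^3-m_nu_n(3m_n^2+3m_nu_n+u_n^2).
\]
Multiplying by $x_n$ and summing over $n$, we obtain
\[
\sum_nx_nm_n^4\in\sum_c\Bigl(\sum_{h(n)\equiv c}x_nm_n\Bigr)f_c^3+Q.
\]
Hence $J\subseteq I+\pi J$. Given $x\in J$, repeated use of this inclusion yields
elements $x_{c,l}\in A$ such that
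\[
x\equiv\sum_c\Bigl(\sum_{l<m}\pi^lx_{c,l}\Bigr)f_c^3\pmod{\pi^mA}
\qquad\text{for every }m.
\]
The four inner sums converge as $m\to\infty$, so $x\in I$.
\end{proof}

Now let $A$ be as in Theorem~\ref{thm:main}. We set up common notation for the two
cases.

If $A=V[[T]]$, put $R=V$, $\pi=T$ and $[x]=x$, and let $v$ be the valuation of
$V$. Take $N=8$. The value group is dense in $\RR$, so we can choose $a_n\in V$
with $1\leq N^nv(a_n)\leq1+2^{-n}$.

If $A=W(R)$, put $\pi=p$ and let $[x]$ be the Teichm\"uller lift. Choose primes
$\mathfrak p_0\subsetneq\mathfrak p_1$ of $R$ and an element
$a\in\mathfrak p_1\setminus\mathfrak p_0$. Let $V'$ be a valuation ring of
$\Frac(R/\mathfrak p_0)$ that dominates $(R/\mathfrak p_0)_{\mathfrak p_1}$. Then
$(V'/\bigcap_ma^mV')_{\sqrt{aV'}}$ is a perfect valuation ring of rank one. It
gives a valuation $v\colon R\to[0,\infty]$, which we normalize by $v(a)=1$. Take
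$N=p^3$ and $a_n=a^{1/N^n}$.

In both cases,
\begin{equation}\label{eq:an}
a_{n+1}^4\mid a_n,\qquad N^nv(a_n)\geq1,\qquad\lim_{n\to\infty}N^nv(a_n)=1.
\end{equation}
Every element of $A$ has a unique expansion $\sum_{m\geq0}[x_m]\pi^m$. For $r>0$,
the Gauss valuation
\[
\nu_r\Bigl(\sum_m[x_m]\pi^m\Bigr)=\inf_m\bigl(v(x_m)+mr\bigr)
\]
is a valuation on $A$; for Witt vectors, see \cite[\S1.4]{FF}. Put $n_j=j(j-1)$ for
$j\geq1$, and fix a nonprincipal ultrafilter $\mathcal U$ on the set of such $j$. Define
\begin{equation}\label{eq:ws}
w_s(x)=\lim_{\mathcal U}\,N^{n_j}\,\nu_{sN^{-2n_j}}(x)\in[0,\infty]
\qquad(x\in A,\ s>0).
\end{equation}
The rescaling makes $w_s(\pi)$ zero. For Witt vectors, this is what allows us to invert $p$ and
use regulators.

\begin{proposition}\label{prop:path}
The family $(w_s)$ is a path on $A$ with $w_s(\pi)=0$. It vanishes on the nonzero
integers if $A=W(R)$, or if $A=V[[T]]$ with $\QQ\subseteq V$. Every walk is followed by some cusp in
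$A$.
\end{proposition}

\begin{proof}
The axioms of a valuation pass to limits in $[0,\infty]$. So do the inequalities
$\nu_r\leq\nu_{r'}\leq(r'/r)\nu_r$ for $r\leq r'$, which give \eqref{eq:path}. We have
$w_s(\pi)=\lim sN^{-n_j}=0$, and $w_s([x])\in\{0,\infty\}$ for $x\in R$. This
proves $w_s(\ZZ)\subseteq\{0,\infty\}$ for $V[[T]]$, and the vanishing on n$\text{onzero}$
integers when $\QQ\subseteq V$. In $W(R)$, a nonzero integer is a power of $\pi$
times a unit, so it has valuation zero.

Let $g$ be a walk. Since $n_{j+1}=n_j+2j$, we can define a walk $h$ by
\[
h(n_j+n)=g(\min\{n,2j-n\})\qquad(j\geq1,\ 0\leq n\leq2j).
\]
It runs along longer and longer initial segments of $g$, retracing each one. In particular,
\begin{equation}\label{eq:h}
h(n_j+n)=g(|n|)\qquad(|n|<j).
\end{equation}
Let $f$ be the cusp obtained from $h$ and $b_n=[a_n]$ by Construction
Lemma~\ref{constr:cusp}. The series defining $f_c$ is already its expansion in powers of
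$\pi$. Therefore
\[
N^{n_j}\nu_{sN^{-2n_j}}(f_c)=
\inf\bigl\{N^{n_j}v(a_{n_j+n})+sN^n\bigm|n\geq-n_j,\ h(n_j+n)\equiv c\pmod 4\bigr\}.
\]
By \eqref{eq:an}, the term indexed by $n$ is at least $\min\{1,s\}N^{|n|}$ for every
$j$. For fixed $n$ it tends to $\ell_n(s)$ as $j\to\infty$. In view of
\eqref{eq:h}, the limit of the infimum is the right side of \eqref{eq:follows}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $0<\lambda<1$, define a walk $g_\lambda$ by setting $g_\lambda(0)=0$, stepping up
at $n$ if $g_\lambda(n)\leq n^\lambda$, and stepping down otherwise. The increments of
$n^\lambda$ lie in $(0,1]$, so by induction $-2\leq g_\lambda(n)-n^\lambda\leq1$.
Hence every nontrivial integral combination of the $g_\lambda$ is unbounded.
By Proposition~\ref{prop:path}, there is a cusp $f^\lambda$ in $A$ that follows $g_\lambda$.
Theorem~\ref{thm:criterion}(i) shows that the classes $\kappa(f^\lambda)$ are
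linearly independent over $\ZZ$. This proves (i).

For (ii), write $n=2j-3$. If $n\equiv3\pmod4$, then $j$ is odd and $j\geq3$, and we take
$L=\QQ$. If the domain $A$ contains a root of unity $\zeta$ of order at least $3$, we may
instead take $L=\QQ(\zeta)$, which is totally imaginary, and any $j\geq3$. In both cases
$\OO_L\subseteq A$, and $K_{2j-1}(\OO_L)$ contains an element $\beta$ of infinite
order \cite{Borel}. By Theorem~\ref{thm:criterion}(ii), the classes
$\beta\cdot\kappa(f^\lambda)\in K_n(A)$ are linearly independent. They all vanish
over $\Frac A$, because $K_{-2}$ of a field is zero.
\end{proof}

\section{Coherent rings and period rings}\label{sec:applications}

We deduce the two remaining statements of the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:coherent}]
The ring $A$ is a local domain with $A/\pi=\OO_F$, and it is coherent by
\cite[Theorem~1.1]{Wang}. Let $M$ be the kernel of a map $A^m\to A^{m'}$. It is finitely
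generated and satisfies $M\cap\pi A^m=\pi M$. So $M/\pi M$ is a finitely generated submodule of
$\OO_F^m$, and is therefore free. By Nakayama's lemma, a lift of a basis defines a
surjection $A^d\to M$. Since $M$ has no $\pi$-torsion, the kernel $M'$ of this
surjection satisfies $M'=\pi M'$, and hence $M'=0$. Thus $M$ is free, which gives the
resolutions of length at most two.

It follows that the bounded derived category of finitely presented modules is
the category of perfect complexes over $A$. The abelian category therefore has the same negative
$K$-groups as $A$ \cite{Schlichting}, and (i) follows from
Theorem~\ref{thm:main}(i). By Bass's fundamental theorem \cite{Bass}, the group
$K_0(A[t_1^{\pm1},t_2^{\pm1}])$ contains $K_0(A)\oplus K_{-2}(A)$ as a direct
summand. It is thus not generated by the free module of rank one, which proves (ii). Part (iii) is a case of
Theorem~\ref{thm:main}(ii).
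\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}]
All the rings in the statement lie between $\Ainf$ and $\Bcrys$. By
Theorem~\ref{thm:criterion}(i) and the proof of Theorem~\ref{thm:main}, it is enough
to extend the path \eqref{eq:ws} to $\Bcrys$. In its construction we take $a=p^\flat$, and we let $v$
be the valuation of $\CC_p^\flat$ with $v(p^\flat)=1$.

Put $\omega=p-[p^\flat]$. The ring $\Acrys$ is the $p$-adic completion of
$D=\Ainf[\omega^m/m!\mid m\geq1]\subseteq\Ainf[1/p]$. Moreover
$\Bcrys=\Acrys[1/\mu]$, where $\mu=[\varepsilon]-1$ and $\varepsilon$ is a compatible
system of primitive $p$-power roots of unity \cite[Definition~3.22]{BMS}. For
$0<r\leq1$ we have $\nu_r(\omega)=r=\nu_r(p)$, so $\nu_r$ is nonnegative on $D$. For
nonzero $x\in D$, the function $r\mapsto\nu_r(x)$ is an infimum of affine
functions, and so is concave. Concavity and nonnegativity on $(0,1]$ give
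\[
\frac{1-r'}{1-r}\,\nu_r(x)\leq\nu_{r'}(x)\leq\frac{r'}{r}\,\nu_r(x)
\qquad(0<r\leq r'<1).
\]
Since $\nu_r(p)>0$, each $\nu_r$ extends by continuity to a valuation on $\Acrys$, and
these inequalities persist. The radii in \eqref{eq:ws} tend to zero, so the same
formula defines a path on $\Acrys$.

It remains to check that $w_s(\mu)=0$. The Frobenius satisfies
$\nu_r(\varphi(x))=p\,\nu_{r/p}(x)$ for $x\in\Ainf$, and
$\varphi(\mu)=\mu\widetilde\omega$ with
$\widetilde\omega=1+[\varepsilon]+\dots+[\varepsilon]^{p-1}$. The image of
$\widetilde\omega$ in $W(\overline{\FF}_p)$ is $p$. The coefficient of $p$ in its Teichm\"uller
expansion is therefore a unit, and $\nu_r(\widetilde\omega)\leq r$. It follows that
\[
\frac{\nu_{r/p}(\mu)}{r/p}\leq\frac{\nu_r(\mu)}{r}+1.
\]
As $\nu_r(\mu)$ is finite and increasing in $r$, this gives
$\nu_r(\mu)=O(r\log(1/r))$ as $r\to0$. Hence
$N^{n_j}\nu_{sN^{-2n_j}}(\mu)=O(n_jN^{-n_j})$ tends to zero, as required.
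\end{proof}

\begin{remark}[Products of regular rings]
The same method applies to $S=\prod_{j\geq1}k[[x,y]]$, for any field $k$. The kernel of
a matrix over $S$ is a product of free modules of bounded rank, and so is finitely
generated and projective. Thus $S$ is regular coherent. Put $\pi=(y,y,\dots)$. Let the $j$-th
component of $b_n$ be $x^{N^{2n_j-n}}$ if $n\leq2n_j$, and $1$ otherwise. Let $w_s$ be
the limit along $\mathcal U$ of the monomial valuations on the factors given by
$x\mapsto N^{-n_j}$ and $y\mapsto sN^{-n_j}$. The computation in
Proposition~\ref{prop:path} shows that every walk is followed by a cusp, so
$K_{-2}(S)\neq0$. This example is not local, but it does not depend on \cite{Wang}.
\end{remark}

\begin{remark}[Other degrees]
Our argument detects classes in $H^1$ of a fiber, and gives no information about
$K_{-n}(\Ainf)$ for $n\geq3$. It also does not decide whether
$K_n(\Ainf)\to K_n(\Frac\Ainf)$ is injective for even $n\geq2$, or whether $K$-theory is
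homotopy invariant on $\Ainf$.
\end{remark}

\end{document}
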